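\documentclass[reqno,centertags,11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\allowdisplaybreaks \numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}

\title[Discretely self-similar blowup with every negative exponent]{Discretely self-similar singular solutions with every negative exponent for the incompressible Euler equations in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every scaling exponent $\alpha\in\,]-1,0[$ and every factor $\lambda>1$ we construct classical backward self-similar and discretely self-similar singular solutions of the incompressible Euler equations in all sufficiently high dimensions $N$. The velocity profiles are of class $C^{1,\gamma}$ and grow exactly like $|y|^{-\alpha}$, and each of them is the blowup limit of a finite energy solution. The solutions are axisymmetric without swirl, and we prove that in this class a nontrivial profile can exist only if $\alpha<-\frac1{N-1}$. Thus the range of exponents is optimal in this class, and the dimension has to grow as $\alpha\to0$. The proof relies on dimension-free estimates of the pressure and on a bootstrapping argument around a solution of the Burgers equation.
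\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the incompressible Euler equations in dimension $N\geq3$,
\begin{equation}\label{eq:euler}
 \partial_tv+v\cdot\nabla v+\nabla p=0,\qquad \mathrm{div}\,v=0,\qquad (x,t)\in\R^N\times\,]-\infty,T[,
\end{equation}
for the velocity $v$ and the pressure $p$. Given $\alpha>-1$ and $\lambda>1$, a solution is \emph{discretely self-similar} with exponent $\alpha$ and factor $\lambda$ if
\[
 v(x,T-\tau)=\lambda^\alpha v(\lambda x,T-\lambda^{1+\alpha}\tau)\qquad\text{for all }x\in\R^N,\ \tau>0 .
\]
Equivalently,
\begin{equation}\label{eq:DSS}
 v(x,t)=\frac{V(y,s)}{(T-t)^{\frac{\alpha}{1+\alpha}}},\qquad y=\frac{x}{(T-t)^{\frac1{1+\alpha}}},\qquad s=\log\frac1{T-t},
\end{equation}
where the profile $V$ has period $S_0=(1+\alpha)\log\lambda$ in $s$ and solves
\begin{equation}\label{eq:profile}
 \partial_sV+\frac{\alpha}{1+\alpha}V+\frac1{1+\alpha}\,y\cdot\nabla V+V\cdot\nabla V+\nabla P=0,\qquad \mathrm{div}\,V=0 .
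\end{equation}
The solution is \emph{self-similar} if $V$ is independent of $s$. Linear potential flows solve \eqref{eq:profile} for every $\alpha$, so one asks for profiles of sublinear growth. The basic question is for which $\alpha$ such profiles exist.

Most of the literature gives necessary conditions. Chae and Shvydkoy \cite{ChaS}, Bronzi and Shvydkoy \cite{BroS}, and Chae and Tsai \cite{ChaTs} used the local energy equality to exclude ranges of exponents and to determine the growth of the energy of a profile. Xue \cite{Xue} treated discretely self-similar profiles with non-decaying asymptotics $|y|^{\epsilon_0}\lesssim\sup_s|V|\lesssim|y|^{\delta}$, $\delta<1$. He showed that only the exponents $-\delta\leq\alpha\leq-\epsilon_0$ are possible, that then
\begin{equation}\label{eq:energy}
 \sup_{s}\int_{|y|\leq r}|V(y,s)|^2\dd y\sim r^{N-2\alpha},\qquad r\gg1,
\end{equation}
and he predicted the behavior $|V|\sim|y|^{-\alpha}$. This leaves every $\alpha\in\,]-1,0[$ as a candidate. For $N=3$, Chae and Wolf \cite{ChaW} excluded $\alpha\geq\frac32$, and Constantin, Ignatova and Vicol \cite{CIV} excluded $\alpha>1$ for smooth self-similar profiles which are axisymmetric or have an outgoing property.

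The first nontrivial classical profile is due to Elgindi \cite{Elg}. It is self-similar, axisymmetric without swirl, and of class $C^{1,\gamma}$ with small $\gamma$. Chen \cite{Chen}, for $N=3$, and Shao, Wei, Zhang and Zhang \cite{SWZZ}, for all $N\geq3$, reached every $\gamma<1-\frac2N$. To our knowledge the published constructions all work in a regime where the concentration rate $\frac1{1+\alpha}$ is large, that is, where $\alpha$ is close to $-1$. In particular, the theorem of \cite{SWZZ} requires this rate to exceed an unspecified threshold. The recent singular solutions with smooth data (see \cite{Zheng,ABC}) come from multi-scale cascades and are not self-similar.

Our first main result shows that the whole interval $]-1,0[$ occurs, with exactly the asymptotics predicted in \cite{Xue}. We write $x=(z,w)\in\R\times\R^m$, where $m=N-1$. A vector field is \emph{axisymmetric without swirl} if it is equivariant under the action of $O(m)$ on $w$.

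\begin{theorem}\label{thm:main}
Let $\alpha\in\,]-1,0[$, $\lambda>1$ and $k\in\mathbb N$. Put $\delta=-\alpha$, and let $f\in C^\infty(]0,\infty[)$ satisfy
\begin{equation}\label{eq:f}
 f(\lambda\rho)=\lambda^{\delta-1}f(\rho),\qquad f'<0<(\rho f)' .
\end{equation}
There are $\eta,\gamma\in\,]0,1[$ and $N_0$ such that for every $N\geq N_0$ the equations \eqref{eq:euler} have a discretely self-similar solution $v$ with exponent $\alpha$ and factor $\lambda$, axisymmetric without swirl, with the following properties.
\begin{enumerate}[(1)]
\item The profile $V$ belongs to $C^1(\R^{N+1})\cap L^\infty_sC^{1,\gamma}_{y,\mathrm{loc}}$, and it is $C^k$ in $y$ for $y\neq0$. Uniformly in $s$,
\[
 |V(y,s)|\sim|y|^{-\alpha}\quad\text{for }|y|\gg1,\qquad |\nabla V(y,s)|\lesssim(1+|y|)^{-1-\alpha}.
\]
In particular \eqref{eq:energy} holds.
\item As $t\to T$, $v(t)$ converges locally uniformly to $-u_*$, where
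\begin{equation}\label{eq:ustar}
 u_*=\Big(F_*+\frac1m\,w\cdot\nabla_wF_*,\ -\frac wm\,\partial_zF_*\Big),\qquad F_*=z\,f\Big(\Big(z^2+\frac{|w|^2}{\eta m}\Big)^{1/2}\Big).
\end{equation}
The solution is self-similar if and only if $f$ is a multiple of $\rho^{\delta-1}$.
\item For every $T>0$ there is a solution $\tilde v\in L^\infty_{\mathrm{loc}}([0,T[\,;C^{1,\gamma}\cap L^2(\R^N))$ with compactly supported vorticity such that $\|\nabla\tilde v(t)\|_{L^\infty}\sim(T-t)^{-1}$ as $t\to T$, and
\[
 \lambda^{-n\alpha}\,\tilde v\big(\lambda^{-n}x,\,T-\lambda^{-n(1+\alpha)}\tau\big)\longrightarrow v(x,T-\tau)\qquad(n\to\infty),
\]
together with the spatial gradient, locally uniformly in $\R^N\times\,]0,\infty[$.
\end{enumerate}
\end{theorem}

For example, $f(\rho)=\rho^{\delta-1}\big(1+c\sin(2\pi\log_\lambda\rho)\big)$ satisfies \eqref{eq:f} for small $|c|$. The choice $c=0$ gives a self-similar solution, and $c\neq0$ gives a solution whose smallest factor is $\lambda$. The velocity at the singular time has H\"older exponent exactly $\delta$, which can be any number in $]0,1[$.

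Our second result shows that, in this symmetry class, neither the restriction $\alpha<0$ nor the dependence of $N_0$ on $\alpha$ can be removed.

\begin{theorem}\label{thm:nec}
Let $N\geq3$, and let $V\in C^1(\R^{N+1})$ be a periodic-in-$s$ solution of \eqref{eq:profile} which is axisymmetric without swirl and satisfies $\sup_s|V(y,s)|=o(|y|)$ as $|y|\to\infty$. If $\alpha\geq-\frac1{N-1}$, then $V$ is independent of $y$.
\end{theorem}

Hence a number $\alpha>-1$ is the exponent of a nonconstant classical sublinear profile, axisymmetric without swirl, in some dimension if and only if $\alpha<0$.

We prove Theorem \ref{thm:main} by solving backward from the singular time. For large $m$, a compression along the $z$-axis is compensated by an expansion of relative size $1/m$ in each of the other directions. The pressure is then of size $\eta$, and the axial velocity nearly solves the Burgers equation. The Burgers flow compresses at the rate $(T-t)^{-1}$, which is slightly too slow for the vorticity profile to be bounded at the origin. We compute the first correction due to the pressure and find that it raises the rate to about $(1+\frac\eta2)(T-t)^{-1}$. This is enough when $m$ is large.

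The smallness of the pressure costs two $z$-derivatives. We recover them from a high-order estimate whose growth rate depends neither on the dimension nor on the number of derivatives.

Several ideas come from earlier work. The formal relation between the Euler equations in infinitely many dimensions and Burgers-type dynamics appears in Drivas and Elgindi \cite{DE} and in Miller \cite{Mil}. Solving backward from a prescribed singular state was used by C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ}. Dimension-free Schauder estimates by means of the heat semigroup go back to Cannarsa and Da Prato \cite{CDP}.

\begin{remark}
Theorem \ref{thm:main} gives no information on $N=3$, nor on the decaying profiles with $0<\alpha<\frac N2$ allowed by \cite{ChaS,Xue}. At the origin our profiles are only $C^{1,\gamma}$, like those of \cite{Elg,Chen,SWZZ}. This is the classical well-posedness class, but it is less than the $C^3$ regularity assumed in \cite{Xue}.
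\end{remark}

The paper is organized as follows. Section \ref{sec:approx} introduces the approximate solutions, the weights and the bootstrap assumptions. Section \ref{sec:high} contains the high-order estimate, and Section \ref{sec:low} closes the bootstrap. Theorems \ref{thm:main} and \ref{thm:nec} are proved in Sections \ref{sec:thm1} and \ref{sec:thm2}. Three auxiliary lemmas on the pressure are collected in Section \ref{sec:lem}.

We write $X\lesssim Y$ or $X=O(Y)$ for $|X|\leq CY$, and $X\sim Y$ for $X\lesssim Y\lesssim X$. Matrices and higher derivatives are always measured in the operator norm. In Sections \ref{sec:approx}--\ref{sec:low} and in Lemmas \ref{lem:heat} and \ref{lem:schauder}, the constants may depend on $\delta,\lambda,f$, but \emph{never on $m$, on $\eta$, or on the truncation parameters $\varepsilon$ and $R$}.

\section{Approximate solutions and adapted weights}\label{sec:approx}

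We reverse time: $u(x,\tau)=-v(x,T-\tau)$ solves the Euler equations for $\tau>0$. By \eqref{eq:f},
\[
 f\sim\rho^{\delta-1},\qquad |f^{(j)}|\lesssim_j\rho^{\delta-1-j},\qquad \beta_0:=\inf\frac{(\rho f)'}{f}\in\,]0,1[ .
\]
Throughout, $\eta$ is small, $m$ is large, and $L:=\sqrt{\eta m}\geq1$. Note that $L/m\leq m^{-1/2}$. We set $\cP=w\cdot\nabla_w$.

\subsection{The approximate solutions}
Fix a smooth function $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty[$. For $0<\varepsilon\leq R$ let
\[
 Y=\Big(\frac{|w|^2}{L^2}+\varepsilon^2\Big)^{1/2},\qquad \rho=(z^2+Y^2)^{1/2},\qquad F=z\,f(\rho)\,\chi(\rho/R).
\]
The field $u_0=\big(F+\frac1m\cP F,\,-\frac wm\partial_zF\big)$ is smooth, compactly supported and divergence free, and $|\nabla^ju_0|\lesssim_j\rho^{\delta-j}$. Let $u$ be the smooth solution with datum $u_0$. It exists as long as $\nabla u$ stays bounded \cite{KP}. Its vorticity is compactly supported, so $\nabla^ju$ decays at least like $|x|^{1-N-j}$. Therefore all weighted suprema below are finite and continuous in time.

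By uniqueness, $u=(\phi,qw)$, where $\phi$ and $q$ are radial in $w$, $\phi$ is odd in $z$, and $q$ is even in $z$. The material derivative is $D=\partial_\tau+\phi\,\partial_z+q\cP$. The condition $\phi_z+mq+\cP q=0$ gives
\begin{equation}\label{eq:q}
 q(z,w)=-\int_0^1t^{m-1}\phi_z(z,tw)\dd t .
\end{equation}
With $A=\nabla u$ and $u_w=qw$, we have $DA=-A^2-\nabla^2p$ and
\begin{equation}\label{eq:g}
 -\Delta p=g:=\phi_z^2+2\nabla_w\phi\cdot\partial_zu_w+(m-1)q^2+(q+\cP q)^2 .
\end{equation}

\subsection{The weights}
To $\ell>0$ and $\tau\geq0$ we associate
\[
 \theta=1+\tau f(\ell),\qquad \sigma=\ell\theta,\qquad \mu=\ell\theta^{1/2},\qquad \nu=\frac{f(\ell)}{\theta}.
\]
Then $\tau\nu=1-1/\theta$, and for fixed $\tau$,
\begin{equation}\label{eq:logder}
 \beta:=\frac{\partial\log\sigma}{\partial\log\ell}\in[\beta_0,1],\qquad 1-\beta\leq\tau\nu,\qquad \theta\beta\geq1,\qquad -\frac{1-\beta_0}{\theta}\leq\frac{\partial\log\nu}{\partial\log\ell}\leq0 .
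\end{equation}
In particular $\theta$ and $\nu$ are nonincreasing in $\ell$, while $\sigma$ and $\mu/\ell^{1/2}$ are increasing. We regard all of these as functions of $(x,\tau)$ by letting $\ell=\ell(x,\tau)$ be the unique solution of
\begin{equation}\label{eq:ell}
 (z/\sigma)^2+(Y/\ell)^2=1 .
\end{equation}
Thus $\ell=\rho$ at $\tau=0$, and always $|z|\leq\sigma$ and $|w|\leq L\ell$. One may think of $\ell$ as the initial scale of the particle at $x$, of $\theta$ as its axial stretching, and of $\nu$ as the stretching rate. Differentiating \eqref{eq:ell} gives
\begin{equation}\label{eq:dell}
 \Big(\beta\frac{z^2}{\sigma^2}+\frac{Y^2}{\ell^2}\Big)\,\mathrm d\log\ell=\frac{z}{\sigma^2}\,(\mathrm dz-\nu z\,\mathrm d\tau)+\frac{Y}{\ell^2}\,\mathrm dY .
\end{equation}
Hence $\ell$ increases with $|z|$ and $|w|$, and by \eqref{eq:logder}, for $0<t\leq1$,
\begin{equation}\label{eq:weights}
 |\partial_z\ell|\lesssim\theta^{-1},\qquad |\nabla_w\ell|\lesssim1,\qquad \ell(z,tw)\geq t\,\ell(z,w),\qquad \nu(tz,w)\leq t^{\beta_0-1}\nu(z,w).
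\end{equation}

From now on $0\leq\tau\leq c_0R^{1-\delta}$, with a small constant $c_0$. We have $\beta_0f\leq F_z\leq f$ where $\rho\leq R$, and $\tau|F_z|\leq\frac12$ elsewhere. So the Burgers equation $\partial_\tau\bar\phi+\bar\phi\,\bar\phi_z=0$ with datum $F$ has the smooth solution
\[
 \bar\phi(z,w,\tau)=F(\zeta,w),\qquad z=\zeta+\tau F(\zeta,w).
\]
Where $\ell\leq R$ we have $\zeta=z/\theta$, $\rho(\zeta,w)=\ell$ and $\bar\phi=\nu z$. Where $\ell>R$ we have $\tau\nu\lesssim c_0$ and $\rho(\zeta,w)\sim\ell$. Since $\nabla\bar\phi=\nabla F/(1+\tau F_z)$ and $1+\tau F_z\sim\theta$, it follows that
\begin{equation}\label{eq:free}
 |\bar\phi|\lesssim\nu|z|,\qquad |\nabla\bar\phi|\lesssim\nu,\qquad |\bar\phi_z-\nu|+\ell\,|\nabla\bar\phi_z|\lesssim\nu/\theta .
\end{equation}

Let $a=\beta_0/100$. For a small $\kappa>0$ we use the local H\"older norm
\[
 \cN_x(h)=\max\Big\{|h(x)|,\ \frac14\sup_{0<|x'-x|\leq\kappa\ell}\Big(\frac{\kappa\ell}{|x'-x|}\Big)^a|h(x')-h(x)|\Big\},\qquad \ell=\ell(x,\tau).
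\]
With suprema taken over the ball $|x'-x|\leq\kappa\ell$,
\begin{equation}\label{eq:Ninter}
 \cN_x(h)\lesssim\sup|h|+(\sup|h|)^{1-a}(\ell\sup|\nabla h|)^a .
\end{equation}
A positive function $W$ of $\ell$ (and $\tau$) is called \emph{moderate of order $n$} if $|\partial\log W/\partial\log\ell|\leq n$. If $\cN_x(h)\leq W(\ell(x))$ for all $x$, then for any two points
\begin{equation}\label{eq:twopt}
 |h(x)-h(x')|\leq4\big(W(\ell(x))+W(\ell(x'))\big)\Big(\frac{|x-x'|}{\kappa\ell(x)}\Big)^a .
\end{equation}
By a derivative of \emph{type $(i,j)$} we mean $\partial=\partial_z^i\partial_{e_1}\cdots\partial_{e_j}$, with unit vectors $e_1,\dots,e_j\in\{0\}\times\R^m$. If $W$ is moderate of order $n$ and $m\geq2n+2$, then \eqref{eq:q}, \eqref{eq:weights} and \eqref{eq:twopt} give
\begin{equation}\label{eq:avg}
 |\partial\phi_z|\leq W\ \text{ everywhere}\quad\Longrightarrow\quad|\partial q|\leq C_nW/m,
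\end{equation}
and the same implication holds with $\cN_x(\cdot)$ in place of $|\cdot|$.

\subsection{The bootstrap assumptions}
Let $e$ be the unit vector of the $z$-axis. For a small $\epsilon_1>0$ we consider the bounds
\begin{gather}
 \cN_x(A-\bar\phi_z\,e\otimes e)\leq\epsilon_1\nu,\label{eq:H1}\\
 \mu\,\cN_x(\partial_zq)+\ell\,\cN_x(\nabla_wq)\leq m^{-3/4}\nu,\qquad \cN_x(\cP A)\leq m^{3/4}\nu .\label{eq:H2}
\end{gather}

\begin{proposition}\label{prop:boot}
There are $\epsilon_1,\kappa,c_0,\eta>0$ such that for all large $m$ and all $0<\varepsilon\leq R$, the solution $u$ exists on $[0,c_0R^{1-\delta}]$ and satisfies \eqref{eq:H1} and \eqref{eq:H2}. It also satisfies \eqref{eq:high} and \eqref{eq:Om} below.
\end{proposition}

Until the end of Section \ref{sec:low} we assume \eqref{eq:H1} and \eqref{eq:H2} on an interval $[0,\tau_1]$ with $\tau_1\leq c_0R^{1-\delta}$. The parameters are chosen in the order
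\[
 M,\quad K,\quad(\epsilon_1,B),\quad\kappa,\quad Q_0,\quad(\theta_*,c_0),\quad\theta_1,\quad\eta,\quad m .
\]
Put $\mathcal E=\nu(\epsilon_1+1/\theta)$.

\begin{lemma}\label{lem:Dw}
If $\epsilon_1$ and $c_0$ are small and $m\geq1/\epsilon_1$, then $\nu/2\leq D\log\theta\leq2\nu$, and
\[
 D\log\ell=O(\mathcal E),\quad D\log\theta=\nu+O(\mathcal E),\quad D\log\mu=\frac\nu2+O(\mathcal E),\quad D\log\nu=-\nu+O\Big(\frac\nu\theta\Big).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:H1}, \eqref{eq:weights} and \eqref{eq:avg}, we have $|\phi-\bar\phi|\lesssim\epsilon_1\nu|z|$ and $|q|\lesssim\nu/m$. Hence \eqref{eq:dell} gives $|D\log\ell|\lesssim\nu(\epsilon_1+1_{\{\ell>R\}})\lesssim\mathcal E$. Now use $D\log\theta=\nu+(\beta-1)D\log\ell$ and $D\log\nu=-\nu+\frac{\partial\log\nu}{\partial\log\ell}D\log\ell$, together with \eqref{eq:logder} and the bound $\tau\nu\lesssim c_0$ on $\{\ell>R\}$.
\end{proof}

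Thus $\theta$ increases from $1$ along each particle trajectory, and along the trajectory
\begin{equation}\label{eq:clock}
 \tfrac12\log\theta\leq\int_0^\tau\nu\dd\tau'\leq2\log\theta,\qquad \int_0^\tau\nu\,\theta^{-c}\dd\tau'\leq\frac2c\quad(c>0).
\end{equation}

\section{High-order estimate of the velocity gradient}\label{sec:high}

The point of the next lemma is that $M$ is independent of $K$.

\begin{lemma}\label{lem:high}
There is $M\geq1$ with the following property. For every integer $K\geq2$ there are $\epsilon_1,\kappa,C>0$ such that, if $\eta$ is small and $m$ is large, every derivative $\partial$ of type $(i,j)$ with $i+j=K$ satisfies
\begin{equation}\label{eq:high}
 \mu^i\ell^j\,\cN_x(\partial A)\leq C\nu\,\theta^M .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Phi=\theta^Me^{B(1-1/\theta)}$, with $M,B\geq1$ to be chosen. In this proof $C$ is independent of $K,M,B,\kappa$, and $C_K$ depends in addition on $K$ only. Define
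\[
 Q=\sup\frac{\mu^i\ell^j\,\cN_x(\partial A)}{\nu\,\Phi},
\]
where the supremum is over $x\in\R^N$, $\tau\leq\tau_1$ and all $\partial$ of order $K$. Put $n=K+M+B+3$. By \eqref{eq:weights} we can fix $\kappa$ so small that Lemma \ref{lem:schauder} applies, and that every moderate function of order $n$ varies by a factor at most $2$ on each box
\[
 \mathcal B_x=\{|z'-z|\leq3\kappa\mu,\ |w'-w|\leq3\kappa\ell\}.
\]
Let $Q_0$ be a large constant, depending on $K$ and $\kappa$, which exceeds twice the value of the above quotient at $\tau=0$. We suppose that $Q\geq Q_0$ and derive a contradiction.

\smallskip\noindent\emph{Step 1: products.} Fix $(x,\tau)$, and freeze the weights at this point. We say that $h$ has size $b$ at order $l$ if $\mu^{i}\ell^{j}\cN_{x'}(\partial h)\leq b$ for all $x'\in\mathcal B_x$ and all $\partial$ of type $(i,j)$ with $i+j=l$.

Suppose that $h$ has size $b^0$ at order $0$ and size $b^1$ at order $l$. Then its derivatives of type $(i,j)$ with $i+j=l'\leq l$ satisfy
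\begin{equation}\label{eq:LK}
 \mu^i\ell^j\cN_x(\partial h)\leq C_l\,(b^0)^{1-l'/l}(b^1+\kappa^{-l}b^0)^{l'/l}.
\end{equation}
Indeed, apply the Landau--Kolmogorov inequality on segments through $x$ to $h$ and to the differences $h(\cdot+\xi)-h$, and then polarize. Neither step involves the dimension. By \eqref{eq:LK} and Young's inequality, a product of derivatives of $h_1$ and $h_2$ of total type $(i,j)$, $i+j=l$, obeys
\begin{equation}\label{eq:prod}
 \mu^i\ell^j\cN_x(\partial'h_1\cdot\partial''h_2)\leq C_l\big(b_1^0b_2^1+b_2^0b_1^1+\kappa^{-l}b_1^0b_2^0\big).
\end{equation}

Write $\nu_0=\nu(x,\tau)$, $\phi=\nu_0z+\phi'$ and $A=\nu_0\,e\otimes e+A'$. By \eqref{eq:H1} and \eqref{eq:free}, $A'$ has size $C\mathcal E$ at order $0$. It has size $CQ\nu\Phi$ at order $K$. By \eqref{eq:H2} and \eqref{eq:avg}, the following sizes hold up to factors independent of $m$ and $Q$:
\begin{center}
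\begin{tabular}{l|l|l}
function & at order $0$ & at high order\\ \hline
$q$ & $\nu/m$ & $Q\nu\Phi/m$ at order $K$\\
$\mu\,\partial_zq$ and $\ell\,\nabla_wq$ & $m^{-3/4}\nu$ & $Q\nu\Phi/m$ at order $K-1$\\
$\cP A$ & $m^{3/4}\nu$ & $m^{1/2}Q\nu\Phi$ at order $K-1$\\
$q+\cP q=-\phi_z-(m-1)q$ & $m^{-1/4}\nu$ & $Q\nu\Phi$ at order $K$
\end{tabular}
\end{center}
Here we used $|w|\leq L\ell\leq m^{1/2}\ell$.

\smallskip\noindent\emph{Step 2: the differentiated equation.} For $\partial$ of type $(i,j)$ we have $[\partial,z]\partial_z=i\partial$ and $[\partial,\cP]=j\partial$. Thus $D\partial A+i\nu_0\partial A=\mathcal R-\nabla^2\partial p$, where
\[
 \mathcal R=-\partial(A^2)-[\partial,\phi']\partial_zA-[\partial,q]\cP A-jq\,\partial A .
\]
Let $i+j=K$. We estimate $\mu^i\ell^j\cN_x(\cdot)$ for each term.

The terms of $\partial(A^2)$ which contain $\nu_0\,e\otimes e$ contribute at most $2Q\nu^2\Phi$. The rest is $\partial(A'^2)$, which contributes $C_K\mathcal EQ\nu\Phi$ by \eqref{eq:prod}.

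Since $\nabla\phi'$ is a row of $A'$ and $\ell\leq\mu$, the second term of $\mathcal R$ is a sum of products of the same kind. It obeys the same bound.

The third term is a sum of products of derivatives of $\nabla q$ and $\cP A$ of total order $K-1$. By the table, it and the fourth term contribute $O(m^{-1/4})Q\nu^2\Phi+O(\nu^2)$, with constants independent of $m$ and $Q$. This is at most $Q\nu^2\Phi$ when $Q_0$ and $m$ are large.

The four terms of $g$ in \eqref{eq:g} are treated in the same way. Choosing $\epsilon_1$ with $C_K\epsilon_1\leq1$, we obtain at every point
\[
 \cN_x(\mathcal R)+\cN_x(\partial g)\leq W:=\Big(C+\frac{C_K}\theta\Big)Q\nu^2\Phi\,\mu^{-i}\ell^{-j}.
\]
The function $W$ is moderate of order $n$. Moreover $\ell W$ is nonincreasing in $\ell$, because $M\geq1$ and $K\geq2$. So Lemma \ref{lem:schauder} gives $\cN_x(\nabla^2\partial p)\leq CW$.

\smallskip\noindent\emph{Step 3: integration along trajectories.} By Lemma \ref{lem:Dw},
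\[
 D\log\frac{\mu^i\ell^j}{\nu\Phi}-i\nu\leq\nu+C_K\mathcal E-\Big(M+\frac B\theta\Big)\frac\nu2 .
\]
Hence $X=\mu^i\ell^j|\partial A|/(\nu\Phi)$, which is at most $Q$, satisfies
\begin{equation}\label{eq:DX}
 \frac{\mathrm dX}{\mathrm d\tau}\leq-\Big(M+\frac B\theta\Big)\frac\nu2X+\Big(C+\frac{C_K}\theta\Big)\nu Q
\end{equation}
along every trajectory.

Next take two trajectories $x(\tau)$ and $x'(\tau)$, evaluate the weights on the first one, and let
\[
 X'=\frac14\Big(\frac{\kappa\ell}{|x'-x|}\Big)^a\frac{\mu^i\ell^j\,|\partial A(x')-\partial A(x)|}{\nu\Phi}.
\]
As long as $|x'-x|\leq\kappa\ell$, we have $|\frac{\mathrm d}{\mathrm d\tau}\log|x'-x||\leq C\nu$, and so $X'$ also satisfies \eqref{eq:DX}. At a time when $|x'-x|=\kappa\ell$ we have $X'\leq\frac14(2Q+Q)$.

Now choose $M\geq4C$ and $B\geq4C_K$, with the constants of \eqref{eq:DX}. Then $X$ and $X'$ decrease whenever they exceed $Q/2$. They are at most $Q/2$ initially, so they never exceed $\frac34Q$. This contradicts the definition of $Q$. Hence $Q<Q_0$, which gives \eqref{eq:high}.
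\end{proof}

\section{Estimates along the particle trajectories}\label{sec:low}

Fix an integer $K\geq\max\{16M,k\}$. Constants may now depend on all the parameters of Lemma \ref{lem:high}. By \eqref{eq:LK}, \eqref{eq:high} and \eqref{eq:avg},
\begin{equation}\label{eq:low}
 |\partial A|+m|\partial q|\lesssim\nu\,\mu^{-i}\ell^{-j}\,\theta^{(i+j)/16}\qquad\text{for $\partial$ of type $(i,j)$, }\ i+j\leq3 .
\end{equation}
A $z$-derivative thus gains the factor $\ell/\mu=\theta^{-1/2}$. Since $\nabla^l\partial_zu=\partial_z\nabla^{l-1}A$, we get
\begin{equation}\label{eq:gain}
 |\nabla^l\partial_zu|+m|\nabla^lq|\lesssim\nu\,\ell^{-l}\,\theta^{-\frac12+\frac l{16}},\qquad l=1,2,3 .
\end{equation}
Since $u_w=qw$ and $|w|\leq L\ell$, it follows that
\begin{equation}\label{eq:uw}
 |\nabla u_w|\lesssim m^{-1/2}\nu,\qquad |\nabla^lu_w|\lesssim m^{-1/2}\nu\,\ell^{1-l}\,\theta^{-\frac12+\frac l{16}},\quad l=2,3 .
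\end{equation}

\subsection{Smallness of the pressure}
By \eqref{eq:g}, \eqref{eq:low} and the identity $q+\cP q=-\phi_z-(m-1)q$,
\begin{equation}\label{eq:gz}
 |\partial_z^ig|\lesssim\Psi_i:=\nu^2\mu^{-i}\theta^{1/2},\qquad i\leq3 .
\end{equation}
Each $\Psi_i$ is moderate and nonincreasing in $\ell$. So \eqref{eq:heatW} below gives
\[
 |\partial_z^ip|\leq\int_0^\infty e^{t\Delta}|\partial_z^ig|\dd t\lesssim\int_0^\infty\Psi_i\big(\ell+\sqrt{t/\eta}\big)\dd t\lesssim\eta\int_\ell^\infty\Psi_i(r)\,r\dd r .
\]
We have $\ell^2\Psi_2=\nu^2\theta^{-1/2}$. Where $\theta\geq2$ this is comparable to $\tau^{-2}(\tau\ell^{\delta-1})^{-1/2}$, and where $\theta\leq2$ it is comparable to $\ell^{2\delta-2}$. We also have $\ell^2\Psi_3=\nu^2/\sigma$. Therefore
\begin{equation}\label{eq:pzz}
 |p_{zz}|\lesssim\eta\nu^2,\qquad |p_{zzz}|\lesssim\eta\nu^2/\sigma .
\end{equation}
Since $p_z=0$ at $z=0$, and $\nu(tz,w)^2\leq\tau^{\beta_0-1}(t^{\beta_0-1}\nu)^{1+\beta_0}$, we also get
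\begin{equation}\label{eq:pz}
 |p_z|\lesssim\eta\,|z|\,\nu^{1+\beta_0}\tau^{\beta_0-1}.
\end{equation}

Differentiating $D\phi=-p_z$ in $z$ gives
\begin{align}
 D\phi_z+\phi_z^2&=-p_{zz}-q_z\cP\phi,\qquad\text{where }\ |q_z\cP\phi|\lesssim m^{-1/2}\nu^2,\label{eq:ricc}\\
 D\phi_{zz}+3\phi_z\phi_{zz}&=-p_{zzz}-2q_z\cP\phi_z-q_{zz}\cP\phi=O(\nu^2\mu^{-1}\theta^{-1/4}).\notag
\end{align}
As $\phi_z=\nu+O(\mathcal E)$, Lemma \ref{lem:Dw} shows that $X=\mu\theta^{1/4}|\phi_{zz}|/\nu$ obeys $DX\leq(-\frac54\nu+O(\mathcal E))X+C\nu$. The constant in $O(\mathcal E)$ is independent of $\epsilon_1$, so $X\lesssim1$ by \eqref{eq:clock}. With \eqref{eq:avg} this yields
\begin{equation}\label{eq:qz}
 \mu\,|q_z|\lesssim m^{-1}\nu\,\theta^{-1/4}.
\end{equation}

\subsection{Comparison with the Burgers solution}

\begin{lemma}\label{lem:comp}
For every $\bar\theta>1$ we have $|\phi_z-\bar\phi_z|\leq C(\bar\theta)(\eta+m^{-1/2})\,\nu$ on $\{\theta\leq\bar\theta\}$.
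\end{lemma}

\begin{proof}
Let the constants depend on $\bar\theta$. By Lemma \ref{lem:Dw} and \eqref{eq:clock}, as long as $\theta\leq\bar\theta$ the quantities $\ell$ and $\nu$ stay comparable to their initial values along a trajectory, and $|z|\lesssim\ell$. The difference $h=\phi-\bar\phi$ satisfies
\begin{align*}
 Dh&=-\bar\phi_zh-p_z-q\cP\bar\phi,\\
 Dh_z&=-(\phi_z+\bar\phi_z)h_z-\bar\phi_{zz}h-q\cP\bar\phi_z-p_{zz}-q_z\cP\phi .
\end{align*}
Initially $h=\cP F/m$, so $|h|+\ell|h_z|\lesssim\ell\nu/m$ at $\tau=0$. The first equation, \eqref{eq:free}, \eqref{eq:pz} and Gr\"onwall's inequality give $|h|\lesssim(\eta+m^{-1/2})\ell\nu$. The second equation and \eqref{eq:pzz} then give the claim.
\end{proof}

\subsection{The first correction due to the pressure}

\begin{lemma}\label{lem:sign}
There is $\theta_*$ such that, if $c_0$ and $\eta$ are small and $m$ is large, then
\[
 \eta/3\leq-\tau^2p_{zz}\leq2\eta/3\qquad\text{on }\{\theta\geq\theta_*\}.
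\]
\end{lemma}

\begin{proof}
Consider any sequence of solutions obeying the bootstrap assumptions, and of points $(x,\tau)$, along which
\[
 \eta\to0,\qquad m\to\infty,\qquad \theta(x,\tau)\to\infty,\qquad \tau R^{\delta-1}\to0 .
\]
It suffices to show that $\tau^2p_{zz}(x,\tau)/\eta\to-\frac12$ along a subsequence. The scaling $u\mapsto\lambda^{-\delta}u(\lambda x,\lambda^{1-\delta}\tau)$ only replaces $(\varepsilon,R)$ by $(\varepsilon/\lambda,R/\lambda)$. So we may assume that $\tau$ converges in $[1,\lambda^{1-\delta}]$. Then $R\to\infty$ and $\ell(x,\tau)\to0$, and hence $z$, $|w|/L$ and $\varepsilon$ tend to zero.

Regard $g$ as a function of $z$ and $r=|w|/L$. Let $\phi_*(z,r,\tau)$ be the Burgers solution with datum $zf(\sqrt{z^2+r^2})$. By \eqref{eq:g}, \eqref{eq:low}, \eqref{eq:uw} and Lemma \ref{lem:comp}, $g\to(\partial_z\phi_*)^2$ locally uniformly on $\{r>0\}$. By \eqref{eq:gz} with $i=3$, the second $z$-derivatives converge too.

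Let $B_t$ be the Gaussian vector with $e^{t\Delta}h(x)=\E h(x+B_t)$. Substituting $t=\eta r^2/2$, we have
\[
 \frac1\eta\,p_{zz}(x)=\int_0^\infty\E\,g_{zz}(x+B_{\eta r^2/2})\,r\dd r .
\]
For fixed $r>0$, the law of large numbers shows that the coordinates $(z,|w|/L)$ of $x+B_{\eta r^2/2}$ tend to $(0,r)$ in probability. By \eqref{eq:gz} and \eqref{eq:heatW}, the random variable under the expectation has $L^2$ norm $O(\Psi_2(r))$, and $r\Psi_2(r)$ is integrable. Hence the limit is $\int_0^\infty\partial_z^2\big((\partial_z\phi_*)^2\big)(0,r)\,r\dd r$.

The datum of $\phi_*$ equals $zf(r)+z^3f'(r)/(2r)+O(z^5)$. So at $z=0$,
\[
 \partial_z\phi_*=\frac{f}{1+\tau f},\qquad \partial_z^2\phi_*=0,\qquad \partial_z^3\phi_*=\frac{3f'}{r(1+\tau f)^4}.
\]
Since $f$ decreases from $\infty$ to $0$, the limit is
\[
 6\int_0^\infty\frac{ff'}{(1+\tau f)^5}\dd r=-\frac6{\tau^2}\int_0^\infty\frac{\xi\dd\xi}{(1+\xi)^5}=-\frac1{2\tau^2}.\qedhere
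\]
\end{proof}

From now on $m$ is large in terms of $\eta$. Enlarging $\theta_*$, we may assume by \eqref{eq:H1} that $b=\tau\phi_z$ lies in $[\frac12,2]$ on $\{\theta\geq\theta_*\}$. On this set, \eqref{eq:ricc} and Lemma \ref{lem:sign} give
\[
 b(1-b)+\eta/4\leq\tau Db\leq b(1-b)+\eta .
\]
So each of the quantities $X=1+\frac\eta8-b$ and $X=b-1-\eta$ obeys $\tau DX\leq-X/2$ whenever it is positive. Suppose that a trajectory reaches $\theta=\theta_*$ at time $\tau_*$. Afterwards $X\leq(\tau_*/\tau)^{1/2}\leq(\theta_*/\theta)^{1/4}$, since $D\log\theta\leq2/\tau$. Consequently
\begin{equation}\label{eq:b}
 1+\eta/8-C\theta^{-1/4}\leq\tau\phi_z\leq1+\eta+C\theta^{-1/4}\qquad\text{everywhere}.
\end{equation}
Because $\theta(tz,w)\geq\theta(z,w)$ for $0<t\leq1$, the upper bound also holds for $\tau\phi/z$. We now use $\tau\nu=1-1/\theta$ where $\theta\geq2$, and $|\phi_z|+|\phi/z|\lesssim\nu$ elsewhere. This gives
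\begin{equation}\label{eq:rate}
 \Big(1+\frac\eta8\Big)\nu-C\nu\theta^{-1/4}\leq\phi_z,\qquad \max\Big\{\phi_z,\frac\phi z\Big\}\leq(1+\eta)\nu+C\nu\theta^{-1/4}.
\end{equation}

\subsection{Decay of the vorticity}
The only nonzero components of the vorticity form the vector $\Omega=\nabla_w\phi-\partial_zu_w\in\R^m$, and
\[
 D\Omega=-\phi_z\Omega-(\nabla_wu_w)\Omega .
\]

\begin{lemma}\label{lem:vort}
We have
\begin{equation}\label{eq:Om}
\begin{aligned}
 |\Omega|&\lesssim L^{-1}\nu\,\theta^{-\eta/20},&\qquad \ell|\nabla\Omega|&\lesssim\nu\,\theta^{3\eta/\beta_0},\\
 |\cP\Omega|&\lesssim L\nu\,\theta^{-\eta/25},& \ell|\nabla\cP\Omega|&\lesssim L\nu\,\theta^{3\eta/\beta_0}.
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Follow a trajectory, and let $\rho_0$ be the initial value of $\ell$. By \eqref{eq:dell} we have $D\log\ell\leq\beta_0^{-1}(\phi/z-\nu)_++|q|$, and moreover $D\log|w|=q=O(\nu/m)$. So \eqref{eq:rate}, Lemma \ref{lem:Dw} with $\epsilon_1$ small, and \eqref{eq:clock} give
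\begin{equation}\label{eq:drift}
 \rho_0\,\theta^{-1/20}\lesssim\ell\lesssim\rho_0\,\theta^{3\eta/\beta_0},\qquad |w|\lesssim L\rho_0\,\theta^{C/m}.
\end{equation}

Apply $\nabla_w^j$, $j\leq2$, to the equation for $\Omega$. The terms in which $\nabla_w^j\Omega$ is multiplied by $\nabla_wu_w$ are $O(m^{-1/2}\nu|\nabla_w^j\Omega|)$. Apart from these and $-\phi_z\nabla_w^j\Omega$, each term contains a factor $\nabla^l\partial_zu$ with $l\geq1$, or a factor $\nabla^lu_w$ with $l\geq2$. By \eqref{eq:low}--\eqref{eq:uw} such terms are $O(\nu^2\ell^{-j}\theta^{-1/4})$, and they are absent for $j=0$.

With \eqref{eq:rate} and Lemma \ref{lem:Dw}, we find that $X_j=|\nabla_w^j\Omega|/\nu$ satisfies
\[
 DX_j\leq\Big(-\frac\eta{10}+C\theta^{-1/4}\Big)\nu X_j+Cj\,\nu\,\ell^{-j}\theta^{-1/4}.
\]
Initially $X_0\lesssim L^{-1}+L/m\lesssim L^{-1}$ and $X_j\lesssim\rho_0^{-j}$. Integrating with the help of \eqref{eq:clock} and \eqref{eq:drift}, we obtain
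\[
 X_0\lesssim L^{-1}\theta^{-\eta/20},\qquad X_j\lesssim\rho_0^{-j}\theta^{-\eta/20}\quad(j=1,2).
\]
Now \eqref{eq:Om} follows from \eqref{eq:drift}; the $z$-derivatives are controlled by \eqref{eq:gain}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:boot}}
At $\tau=0$, the left sides of the three inequalities in \eqref{eq:H1} and \eqref{eq:H2} are $O(\nu/L)$, $O(\nu/m)$ and $O(L\nu)$. So for large $m$ these inequalities hold initially with an additional factor $\frac12$. We show that they hold with this factor on all of $[0,\tau_1]$.

Since $a=\beta_0/100$, we have $3a/\beta_0\leq(1-a)/25$. Thus \eqref{eq:Ninter} and \eqref{eq:Om} give
\[
 \cN_x(\Omega)\lesssim L^{a-1}\nu,\qquad \cN_x(\cP\Omega)\lesssim L\nu .
\]
The entries of $A$ are $\phi_z$, $\nabla u_w$ and $\nabla_w\phi=\Omega+\partial_zu_w$. Hence \eqref{eq:gain} and \eqref{eq:uw} show that $\cN_x(\cP A)\lesssim L\nu\leq m^{1/2}\nu$ and $\ell\,\cN_x(\nabla_wq)\lesssim\nu/m$. By \eqref{eq:low} we have $\mu\ell|\nabla q_z|\lesssim m^{-1}\nu\theta^{1/8}$. Together with \eqref{eq:qz} and \eqref{eq:Ninter}, this gives $\mu\,\cN_x(q_z)\lesssim\nu/m$. So \eqref{eq:H2} is improved for large $m$.

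For \eqref{eq:H1}, the entries of $A$ other than $\phi_z$ contribute $O(L^{a-1}+m^{-1/2})\nu$. It remains to consider $d=\phi_z-\bar\phi_z$. By \eqref{eq:rate}, \eqref{eq:gain} and \eqref{eq:free},
\[
 |d|+\ell|\nabla d|\lesssim(\eta+\theta^{-1/4})\nu .
\]
So there is $\theta_1$ such that $\cN_x(d)\leq\epsilon_1\nu/4$ on $\{\theta\geq\theta_1\}$ for all small $\eta$. On $\{\theta\leq\theta_1\}$, Lemma \ref{lem:comp} and \eqref{eq:Ninter} give $\cN_x(d)\leq C(\theta_1)(\eta+m^{-1/2})^{1-a}\nu$. Fixing $\eta$ small and then taking $m$ large improves \eqref{eq:H1}.

Finally, \eqref{eq:H1} gives $|\nabla u|\lesssim\nu\leq f(\varepsilon)$, so the solution can be continued. The proposition follows by continuity. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:thm1}

Fix $\eta$ as in Proposition \ref{prop:boot}. In this section constants may depend on $m$, with the exception of $C_1$ below. Let $u^{\varepsilon,R}$ be the approximate solutions. They are odd in $x$. Since $\rho\leq\sigma$, we have $\nu\lesssim\rho^{\delta-1}$, and also $\nu\leq1/\tau$. So, uniformly in $\varepsilon$ and $R$,
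\begin{equation}\label{eq:class}
 |u|\leq C|x|^\delta,\qquad |\nabla u|\leq\min\{C|x|^{\delta-1},\,C_1/\tau\},\qquad \partial_\tau u+u\cdot\nabla u=\cT(u\cdot\nabla u).
\end{equation}
Here $C_1$ is independent of $m$, and $\cT=\nabla\Delta^{-1}\mathrm{div}$ is the operator of Lemma \ref{lem:odd}.

\subsection{Passage to the limit}
Let $\tau$ range over a compact subset of $]0,\infty[$, so that $\theta\sim1+\ell^{\delta-1}$. Put $\gamma=(1-\delta)\eta/60$ and $\hat\ell=\min\{1,\ell\}$. By \eqref{eq:Om},
\[
 |\Omega|\lesssim\hat\ell^{\,3\gamma},\qquad |\nabla\Omega|\lesssim\hat\ell^{\,-2}.
\]
Recall that $\ell$ is Lipschitz in $x$. For nearby points $x,x'$ we use the second bound if $|x-x'|\leq\hat\ell(x)^3$, and the first bound otherwise. This shows that $\Omega$ is bounded in $C^\gamma(\R^N)$. By interior elliptic regularity, $u^{\varepsilon,R}$ is bounded in $C^{1,\gamma}_{\mathrm{loc}}$. By \eqref{eq:high} it is also bounded in $C^{K+1}_{\mathrm{loc}}(\R^N\setminus\{0\})$.

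Up to $\tau=0$, the fields $u^{\varepsilon,R}$ are uniformly $C^\delta$ in $x$ by \eqref{eq:class}. Their time derivatives are bounded in $L^2_{\mathrm{loc}}$, by Lemma \ref{lem:odd} and the bound $|u\cdot\nabla u|\lesssim|x|^{2\delta-1}$.

Along a sequence $\varepsilon\to0$, $R\to\infty$, they therefore converge locally uniformly on $\R^N\times[0,\infty[$, and their gradients converge for $\tau>0$. The limit $u$ is odd and divergence free, satisfies \eqref{eq:class}, and has the datum $u_*$ of \eqref{eq:ustar}. For $\tau>0$ the pressure gradient is continuous in time with values in $L^2_{\mathrm{loc}}$, and it is locally bounded in $C^{1,\gamma}$ by elliptic regularity. Hence $u\in C^1(\R^N\times\,]0,\infty[)$.

\subsection{Uniqueness}
The self-similarity of $u$ will follow from the next lemma.

\begin{lemma}\label{lem:uniq}
Let $N>2C_1$. Two odd, divergence free solutions of \eqref{eq:class}, continuous on $\R^N\times[0,\infty[$, coincide if they have the same datum.
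\end{lemma}

\begin{proof}
Let $h=u-\tilde u$ be the difference. The field $u\cdot\nabla u-\tilde u\cdot\nabla\tilde u$ has the same divergence as $G=h\cdot\nabla(u+\tilde u)$. Hence
\[
 \partial_\tau h+u\cdot\nabla h+h\cdot\nabla\tilde u=\cT G .
\]
Put $I_r=\sup_{\tau\leq1}\int|h|^2\langle x\rangle^{-r}\dd x$. By \eqref{eq:class}, $I_r\lesssim1$ for $r\in\,]N+2\delta,N+2[$.

Suppose that $I_r<\infty$ for some $r\in\,]0,N+2[$. On the unit ball we have $|G|+|h\cdot\nabla\tilde u|\lesssim|x|^{2\delta-1}$. So \eqref{eq:class} and Lemma \ref{lem:odd} give
\[
 \int\big(|\cT G|^2+|h\cdot\nabla\tilde u|^2\big)\langle x\rangle^{2(1-\delta)-r}\dd x\lesssim1+I_r .
\]
Multiply the equation by $\varphi h$, where $\varphi=\langle x\rangle^{1-\delta-r}\chi(|x|/R')$, and note that $|u\cdot\nabla\varphi|\lesssim\langle x\rangle^{-r}$. Letting $R'\to\infty$ gives $I_{r-(1-\delta)}\lesssim1+I_r$. After finitely many steps we get $\|h(1)\|_{L^2}\leq C$, where $C$ depends only on $N$, $\delta$ and the constants in \eqref{eq:class}.

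The conditions \eqref{eq:class} are invariant under $u\mapsto\Lambda^{-\delta}u(\Lambda x,\Lambda^{1-\delta}\tau)$ for every $\Lambda>0$. Hence
\[
 \|h(\tau)\|_{L^2}\leq C\tau^{(\delta+N/2)/(1-\delta)}\qquad\text{for all }\tau>0 .
\]
For $\tau>0$ the field $\cT G$ is now a gradient in $L^2$, so it is orthogonal to $h$. The usual energy estimate then shows that $\tau^{-C_1}\|h(\tau)\|_{L^2}$ is nonincreasing. This quantity tends to zero as $\tau\to0$, so $h=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}-(1) and (2)}
Take $N_0>2C_1$. By \eqref{eq:f} we have $u_*(x)=\lambda^{-\delta}u_*(\lambda x)$. So Lemma \ref{lem:uniq} gives $u(x,\tau)=\lambda^{-\delta}u(\lambda x,\lambda^{1-\delta}\tau)$. Thus $v(x,t)=-u(x,T-t)$ is discretely self-similar with exponent $\alpha=-\delta$. The regularity of $V$ and the upper bounds have been proved above.

The axial component of $u_*$ is nonzero for $z\neq0$, because $\rho f'>-f$. The other component is nonzero for $z=0$, $w\neq0$. Hence $|u|\gtrsim1$ on $\{1\leq|x|\leq\lambda\}$ for small $\tau$. By scaling, $|V|\gtrsim|y|^{\delta}$ for $|y|\gg1$.

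If $f$ is a multiple of $\rho^{\delta-1}$, then $u_*$ is homogeneous, and $v$ is self-similar by Lemma \ref{lem:uniq}. Conversely, if $v$ is self-similar, then $u_*(z,0)=zf(|z|)e$ is homogeneous of degree $\delta$. \qed

\subsection{Proof of Theorem \ref{thm:main}-(3)}
Fix $R$ with $c_0R^{1-\delta}\geq T$, and let $\tilde u$ be a limit of $u^{\varepsilon,R}$ as $\varepsilon\to0$. It has finite energy by energy conservation. Its vorticity is compactly supported, because $|u^{\varepsilon,R}|\leq C|x|^\delta$ and the supports are transported by the flow. Outside this support $\tilde u$ is harmonic. Therefore $\tilde u\in L^\infty_{\mathrm{loc}}(]0,T];C^{1,\gamma}\cap L^2)$.

The rescaled field $\lambda^{n\delta}\tilde u(\lambda^{-n}x,\lambda^{-n(1-\delta)}\tau)$ is a limit of approximate solutions with parameter $\lambda^nR$, so it obeys the uniform bounds above. Every limit point as $n\to\infty$ satisfies \eqref{eq:class} with datum $u_*$. By Lemma \ref{lem:uniq} it equals $u$.

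This is the stated convergence for $\tilde v(x,t)=-\tilde u(x,T-t)$. The upper bound on $\nabla\tilde v$ is contained in \eqref{eq:class}, and the lower bound follows from the convergence. \qed

\section{Proof of Theorem \ref{thm:nec}}\label{sec:thm2}

Let $u(x,\tau)=-v(x,T-\tau)$, with $v$ given by \eqref{eq:DSS}. Write $r=|w|$ and $\omega=\partial_ru_z-\partial_zu_r$, where $u_z$ and $u_r$ are the axial and radial components. Kelvin's theorem holds for $C^1$ solutions, so the flow preserves $\omega\,\mathrm dr\wedge\mathrm dz$. It also preserves $r^{m-1}\mathrm dr\wedge\mathrm dz$. Hence $\omega/r^{m-1}$ is constant along trajectories.

Suppose that $\omega(\cdot,\tau_0)\not\equiv0$ for some $\tau_0>0$. Choose a compact set $S\subset\{r>0\}$ of positive volume on which $|\omega(\cdot,\tau_0)|\gtrsim r^{m-1}$. Let $S_\tau$ be its image under the flow at time $\tau\geq\tau_0$.

Since $V$ is sublinear, the field $\frac y{1+\alpha}+V$ points outward on all large spheres. Increasing $\tau$ means decreasing $s$, so $S_\tau$ stays in a fixed ball in the variable $y$. Thus on $S_\tau$ we have
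\[
 |z|\lesssim\tau^{\frac1{1+\alpha}},\qquad r^{m-1}\lesssim|\omega|\lesssim\tau^{-1}.
\]
In particular $S_\tau$ approaches the axis in the variable $y$. The vorticity profile is continuous and periodic, and by symmetry it vanishes on the axis. Hence in fact $r^{m-1}=o(\tau^{-1})$ uniformly on $S_\tau$. Therefore
\[
 0<|S|=|S_\tau|=o\big(\tau^{\frac1{1+\alpha}-\frac m{m-1}}\big)\qquad\text{as }\tau\to\infty .
\]
This forces $\frac1{1+\alpha}>\frac m{m-1}$, that is, $\alpha<-\frac1{N-1}$.

So for $\alpha\geq-\frac1{N-1}$ the vorticity vanishes. Then $V(\cdot,s)$ is harmonic and sublinear, hence constant. \qed

\section{Auxiliary lemmas: estimation of the pressure}\label{sec:lem}

In the first two lemmas $\tau$ is fixed and $\ell=\ell(x)$ is given by \eqref{eq:ell}. We denote by $B_t=(B_t^z,B_t^w)$ the centered Gaussian vector with covariance $2t\,\mathrm{Id}$, so that $e^{t\Delta}h(x)=\E h(x+B_t)$.

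\begin{lemma}\label{lem:heat}
Let $n\geq1$ and $m\geq2n+4$. Then
\begin{equation}\label{eq:heat}
 \E\,\ell(x+B_t)^{-n}\leq C_n\big(\ell+\sqrt{t/\eta}\big)^{-n}.
\end{equation}
Moreover, let $W$ be nonincreasing and moderate of order $n$, and let $m\geq16n+4$. Then there is $\kappa_n>0$ such that
\begin{align}
 \big(\E\,W(\ell(x+B_t))^4\big)^{1/4}&\leq C_n\,W\big(\ell+\sqrt{t/\eta}\big)&&\text{for all }t>0,\label{eq:heatW}\\
 \big(\E\,W(\ell(x+B_t))^4\big)^{1/4}&\leq2\,W(\ell)&&\text{for }t\leq\kappa_n^2\ell^2.\label{eq:heatS}
\end{align}
\end{lemma}

\begin{proof}
We have $\ell(x+B_t)\geq|w+B_t^w|/L$, and
\begin{equation}\label{eq:mom}
 L^n\,\E|w+B^w_t|^{-n}\leq L^n\,\E|B^w_t|^{-n}=\frac{L^n\,\Gamma(\frac{m-n}2)}{(4t)^{n/2}\,\Gamma(\frac m2)}\leq C_n\Big(\frac\eta t\Big)^{n/2}.
\end{equation}
For \eqref{eq:heat} it remains to bound the expectation by $C_n\ell^{-n}$. If $Y\geq\ell/2$, this holds because $\ell\geq Y$ everywhere and $Y^{-n}$ is superharmonic in $w$.

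Otherwise $|z|\geq\sigma/2$ by \eqref{eq:ell}. On the event $|B_t^z|\leq\sigma/4$ we then have $\sigma(x+B_t)\geq\sigma/4$, and so $\ell(x+B_t)\gtrsim\ell$. The complementary event is independent of $B_t^w$, and its probability is at most $C_n(t/\ell^2)^{n/2}$. On that event we use \eqref{eq:mom}. This proves \eqref{eq:heat}.

Since $W(\ell')\leq W(r)\max\{1,(r/\ell')^n\}$ for all $r,\ell'>0$, the bound \eqref{eq:heatW} follows from \eqref{eq:heat} with exponent $4n$.

For \eqref{eq:heatS}, let $\hat w$ be a unit vector with $w=|w|\hat w$. The function $\ell$ is Lipschitz and increases with $|w|$, so
\[
 \ell(x+B_t)\geq\ell-C\big(|B^z_t|+|B^w_t\cdot\hat w|\big).
\]
Thus $\max\{1,\ell/\ell(x+B_t)\}\to1$ in probability as $t/\ell^2\to0$, uniformly in all parameters. By \eqref{eq:heat}, the moments of order $8n$ of this random variable are bounded. So its moments of order $4n$ tend to $1$, and \eqref{eq:heatS} follows.
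\end{proof}

\begin{lemma}\label{lem:schauder}
Let $W$ be moderate of order $n$, with $\ell W$ nonincreasing. Let $\kappa$ be small and $m$ large in terms of $n$, and let $\eta$ be small in terms of $n$ and $\kappa$. If $h$ is smooth and integrable and $\cN_x(h)\leq W(\ell(x))$ for all $x$, then
\[
 \cN_x(\nabla^2\Delta^{-1}h)\leq C\,W(\ell(x)),
\]
where $C$ is independent of $n$ and $\kappa$.
\end{lemma}

\begin{proof}
Let $j\in\{2,3\}$, and let $e_1,\dots,e_j$ be unit vectors in $\R^N$. Denote by $B_t^\parallel$ the projection of $B_t$ onto their span. Then
\[
 \partial_{e_1}\cdots\partial_{e_j}e^{t\Delta}h(x)=t^{-j/2}\,\E\big[H\,h(x+B_t)\big],
\]
where $H$ is a polynomial in $B_t^\parallel/\sqrt t$ with mean zero and universally bounded moments.

Let $B_t'$ be obtained from $B_t$ by replacing $B_t^\parallel$ with an independent copy. Then $\E[H\,h(x+B'_t)]=0$, and $B_t-B_t'$ is a Gaussian vector in at most three dimensions. We bound $h(x+B_t)-h(x+B_t')$ by \eqref{eq:twopt}. H\"older's inequality and \eqref{eq:heatS}, applied to $W$ and to $\ell^{-a}$, give
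\begin{equation}\label{eq:short}
 |\nabla^je^{t\Delta}h(x)|\leq Ct^{-j/2}\Big(\frac{\sqrt t}{\kappa\ell}\Big)^aW(\ell)\qquad\text{for }t\leq\kappa^2\ell^2 .
\end{equation}
By \eqref{eq:heatW} and the monotonicity of $\ell W$, we also have
\begin{equation}\label{eq:long}
 |\nabla^je^{t\Delta}h(x)|\leq C_nt^{-j/2}\,\ell\sqrt{\frac\eta t}\;W(\ell)\leq t^{-j/2}\,\frac{\kappa\ell}{\sqrt t}\,W(\ell),
\end{equation}
provided that $C_n\sqrt\eta\leq\kappa$. In particular \eqref{eq:short} holds for all $t>0$.

Now $\nabla^2\Delta^{-1}h=-\int_0^\infty\nabla^2e^{t\Delta}h\dd t$. The pointwise bound follows from \eqref{eq:short} and \eqref{eq:long} by splitting the integral at $t=\kappa^2\ell^2$.

For $|x-x'|\leq\kappa\ell$, the functions $\ell$ and $W$ vary by a factor at most $2$ on the segment $[x,x']$. We use \eqref{eq:short} with $j=2$ for $t\leq|x-x'|^2$, and with $j=3$ along the segment for larger $t$. This bounds the difference of the values at $x$ and $x'$ by $C(|x-x'|/\kappa\ell)^aW(\ell)$.
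\end{proof}

In the last lemma the constant is allowed to depend on $N$.

\begin{lemma}\label{lem:odd}
For $-N<r<N+2$, the operator $\cT=\nabla\Delta^{-1}\mathrm{div}$ extends to a bounded operator on the odd vector fields in $L^2(\langle x\rangle^{-r}\mathrm dx)$. It vanishes on those which are divergence free.
\end{lemma}

\begin{proof}
The kernel $\mathcal K$ of $\cT$ is even and homogeneous of degree $-N$. On odd fields it may be replaced by $\frac12(\mathcal K(x-x')-\mathcal K(x+x'))$, which is $O(|x||x'|^{-N-1})$ for $|x'|\geq2|x|$. Let $S_0'$ be the unit ball, and let $S_j'=\{2^{j-1}\leq|x|<2^j\}$ for $j\geq1$. Using the $L^2$ boundedness of $\cT$ for neighboring shells, we obtain
\[
 \|\cT h\|_{L^2(S_j')}\lesssim\sum_{l\leq j}2^{(l-j)\frac N2}\|h\|_{L^2(S_l')}+\sum_{l>j}2^{(j-l)(\frac N2+1)}\|h\|_{L^2(S_l')}.
\]
The weighted bound follows from Young's inequality for sequences.

If $\mathrm{div}\,h=0$, then $\cT h$ is curl free and divergence free, hence harmonic. It is an odd element of $L^2(\langle x\rangle^{-r}\mathrm dx)$ with $r<N+2$, so it vanishes.
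\end{proof}

\end{document}
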